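\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[subsubsection]{Remark}

\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\FM}{FM}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Free}{Free}
\DeclareMathOperator{\im}{im}
\newcommand{\Ho}{\mathrm{H}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
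\newcommand{\dbar}{\bar\partial}

\title[Homological stability and energy barriers]{Homological stability and energy barriers for rational curves on Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Segal's theorem on spaces of rational functions holds for every Fano manifold up to a bounded amount of energy. An $i$-cycle of holomorphic spheres which bounds among continuous maps already bounds among maps whose energy exceeds the minimum by less than a constant, and this constant does not depend on the degree of the spheres. For Fano complete intersections of any index and dimension at least three, the constant tends to zero as the degree grows. No curves are discarded, although the Cohen--Jones--Segal conjecture in its literal form fails already for cubic threefolds. The proof rests on a finite generation theorem for the homology of a space of bubble trees, which we deduce from a vanishing line for the compactly supported cohomology of spaces of rational curves.
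\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Let $X$ be a complex Fano manifold with a base point $x$. For $\beta\in \Ho_2(X,\ZZ)$, consider the inclusion
\[
\Hol_\beta\subset \Omega_\beta
\]
of the space of based holomorphic maps $\PP^1\to X$ of class $\beta$ into the corresponding component of the double loop space $\Omega=\Omega^2X$. Segal~\cite{Seg} proved that for $X=\PP^n$ this is a homotopy equivalence in a range which grows with the degree. The conjecture of Cohen--Jones--Segal predicts a similar approximation for Fano manifolds in general (see~\cite{CJS} and the survey~\cite{Tan}).

Such results are known for Grassmannians and flag manifolds~\cite{Kir,BHMM}, for toric varieties and certain other varieties with a solvable group action~\cite{Gue,BHM}, and for a cone of classes on quartic del Pezzo surfaces~\cite{DLTT}. Browning--Sawin~\cite{BS} conjectured a version for affine hypersurfaces. Ho~\cite[\S1.6.2]{Ho}, having explained homological stability for spaces of $0$-cycles by factorization homology, asked whether methods of that kind reach spaces of maps.

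\subsubsection{}
The literal statement is false. Six lines pass through a general point of a cubic threefold, and in every degree the covers of each line form a connected component of $\Hol_\beta$ \cite[Example 1.1.5]{Ber}.

A stable statement does hold in general. Beraldo~\cite{Ber} recently showed that for $x$ very general, $\bigsqcup_\beta\Hol_\beta$ becomes weakly equivalent to $\Omega$ after one glues on a suitable sphere infinitely often. That theorem kills each unstable class after a number of gluings which depends on the class. It gives no control that is uniform in $\beta$, and such control is the content of homological stability.

\subsubsection{}
The traditional reason to expect stability comes from Morse theory. Fix a K\"ahler form $\omega$. The Dirichlet energy of a map $u\colon S^2\to X$ is
\[
E(u)=\int u^*\omega+e(u),\qquad e(u)=\int|\dbar u|^2 .
\]
The first term depends only on $\beta$. We call $e(u)$ the \emph{excess} of $u$, and put
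\[
\Omega_\beta^{<c}=\{u\in\Omega_\beta : e(u)<c\}.
\]
Thus $\Hol_\beta$ is the locus where $e=0$. The expectation is that, for large $\beta$, the low-dimensional topology of $\Omega_\beta$ is settled at the bottom of the energy scale.

\subsection{The goal of this paper}
We prove a form of this expectation for all Fano manifolds. Homology is taken with integer coefficients.

\begin{thm}\label{thm:A}
Let $X$ be a Fano manifold with a K\"ahler metric and a base point, and let $i\geq0$. There is a constant $C$ such that, for every class $\beta$, the maps
\[
\Ho_i(\Hol_\beta)\to \Ho_i(\Omega_\beta^{<C})\qquad\text{and}\qquad \Ho_i(\Hol_\beta)\to \Ho_i(\Omega_\beta)
\]
have the same kernel.
\end{thm}

\begin{thm}\label{thm:B}
Let $X$ be a smooth Fano complete intersection of dimension at least $3$ in a projective space. For every $i\geq 0$ and $\eps>0$, the conclusion of Theorem~\ref{thm:A} holds with $C=\eps$ for all $\beta$ of sufficiently large degree.
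\end{thm}

The surjectivity half of Segal's theorem follows from~\cite{Ber}. Combining the two halves gives the following.

\begin{cor}\label{cor:iso}
Let $x$ be very general, and let $S\subset \Ho_2(X,\ZZ)$ be the monoid of classes of based holomorphic spheres. For each $i$ there are $C$ and $\beta_0$ such that
\[
\im\bigl(\Ho_i(\Hol_\beta)\to \Ho_i(\Omega^{<C}_\beta)\bigr)\xrightarrow{\ \sim\ }\Ho_i(\Omega_\beta)\qquad\text{for all }\beta\in\beta_0+S.
\]
If $b_2(X)=1$, this covers all classes of large degree. If $X$ is as in Theorem~\ref{thm:B}, any $C>0$ works in large degree.
\end{cor}

\begin{rmk}
These results do not say that $\Ho_i(\Hol_\beta)\to \Ho_i(\Omega_\beta)$ is an isomorphism, and the cubic threefold shows that the energy window cannot be removed. We do not prove the conjecture for a distinguished component of $\Hol_\beta$, and our constants are not effective. On the other hand, the two theorems need no genericity of $X$ or $x$, and no assumption on the dimension or smoothness of $\Hol_\beta$. Theorem~\ref{thm:B} includes every smooth hypersurface of index one or two and dimension at least three.
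\end{rmk}

\subsection{An outline of our strategy and results}
\subsubsection{Pearly trees}
The main difficulty with rational curves on a general Fano manifold is that a bubble cannot be attached or removed freely. It may be obstructed, and it may exist only at special points of $X$. Both problems disappear at an arbitrarily small cost in energy, because a long thin neck can follow any path in $X$ almost for free.

We therefore study the space $\cP=\bigsqcup_\beta\cP_\beta$ of \emph{pearly trees}: trees of holomorphic spheres joined by paths. It contains $\Hol_\beta$, it has a homotopy commutative product, and its compact families can be realized by maps of arbitrarily small excess. The technical core of the paper is the following.

\begin{thm}[Theorem~\ref{thm:fg}]
There are finitely many pearly trees $y_1,\dots,y_a$ such that, for each $i$, the group $\Ho_i(\cP)=\bigoplus_\beta \Ho_i(\cP_\beta)$ is a finitely generated module over $\ZZ[y_1,\dots,y_a]$.
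\end{thm}

Theorem~\ref{thm:A} follows because the kernel of $\Ho_i(\cP)\to \Ho_i(\Omega)$ is then finitely generated. Its generators die at some finite excess, and multiplying by the $y_j$ costs no excess.

\subsubsection{A vanishing line}
The space $\cP$ has a filtration whose associated graded is a free $E_2$-algebra. The generators are built from the Borel--Moore homology of the spaces of rational curves. We show in Proposition~\ref{prop:vanish} that this homology vanishes in a range which is linear in the degree, however singular these spaces are. This is the only place where the Fano condition has a quantitative role.

\subsubsection{Small energy}
For any Fano manifold, gluing on enough copies of one sphere removes almost all the excess from a compact family (Proposition~\ref{prop:graft}). By finite generation, a fixed number of copies kills the kernel at excess $\eps$ in all degrees at once (Corollary~\ref{cor:lag}). When the spaces $\cP_\beta$ are connected, classes of large degree already contain these copies. We check connectedness for complete intersections.

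\subsection{Other links to the literature}
\subsubsection{}
Deducing stability from a bound on the generators of a Koszul dual object is the method of~\cite{Ho} for commutative algebras, and of~\cite{KM,GKRW} for $E_k$-algebras. Finite generation over a ring of components, as a substitute for stability, is familiar from Hurwitz spaces~\cite{EVW,BM}. Trees of curves joined by paths resemble the clusters of Cornea--Lalonde~\cite{CL}, and our model is a variant of the $W$-construction of Boardman--Vogt~\cite{BV}.

\subsubsection{}
The proof of the vanishing line combines the Lefschetz theorem for quasi-projective varieties~\cite{GM} with the descent argument behind the contractibility of the Ran space~\cite{BD}. Lowering the energy by inserting many small bubbles goes back to Taubes~\cite{Tau}, and was applied to holomorphic curves by Donaldson~\cite{Don}, Gournay~\cite{Gou} and Beraldo~\cite{Ber}. We need only its elementary first step.

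\subsection{Future work}
It is natural to ask whether Theorem~\ref{thm:B} holds for every Fano manifold when $x$ is very general and $\beta$ is deep in the cone of movable curves. One would also like to know how $C$ grows with $i$.

\subsection{An outline of the paper}
We fix notation in \S\ref{sec:prelim} and prove the vanishing line in \S\ref{sec:vanish}. Pearly trees are defined in \S\ref{sec:pearly}, where we prove finite generation. In \S\ref{sec:real} we turn them into maps and prove Theorem~\ref{thm:A}. Theorem~\ref{thm:B} is proved in \S\ref{sec:small}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}
\subsubsection{}
Throughout, $X\subset\PP^N$ is a Fano manifold of dimension $n$. It is rationally connected and simply connected~\cite{Kol}. We write $\deg\gamma=-K_X\cdot\gamma$. Only finitely many classes of rational curves have degree below a given bound. We identify $\PP^1=S^2=\CC\cup\{\infty\}$, with base point $\infty$. The variety of all maps $\PP^1\to X$ of class $\gamma$, with no base condition, is denoted $\Mor_\gamma$.

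\subsubsection{}
Let $G\cong\mathbb{R}^3$ be the group of maps $z\mapsto az+b$ with $a>0$ and $b\in\CC$. Let $\Conf_k(\CC)$ be the ordered configuration space. We use two real Fulton--MacPherson spaces~\cite{Sin}. The first, $\FM(k)$, is the compactification of $\Conf_k(\CC)/G$, with $\FM(0)$ and $\FM(1)$ taken to be points. The second, $\FM_k(\CC)$, is the enlargement of $\Conf_k(\CC)$ in which points may collide but may not go to infinity. Recording the centre, size and shape of a configuration gives
\begin{equation}\label{eq:FM}
\FM_k(\CC)\cong\CC\times[0,\infty)\times\FM(k)\qquad(k\geq2).
\end{equation}

\subsection{Maps of small excess}\label{sub:ops}
We take $\Omega$ to consist of maps in $C^0\cap W^{1,2}$, with the norm topology. This does not change its weak homotopy type. The excess is continuous, and it is invariant under M\"obius transformations. We embed $X$ in a Euclidean space and write $\pi$ for the nearest point retraction onto $X$.

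A cutoff function which is linear in $\log|z|$ across an annulus has Dirichlet energy tending to zero as the modulus of the annulus grows. Hence a compact family of maps can be deformed, by an arbitrarily small amount, into a family of smooth maps that are constant near $\infty$. For such maps we have three operations. The estimates are uniform over compact families.
\begin{enumerate}[(i)]
\item \emph{Products.} Placing $u,u'\in\Omega$ in two disjoint discs gives the loop product $u\cdot u'$. Its excess is $e(u)+e(u')$.
\item \emph{Necks.} Given $w$ and a Lipschitz path from $y$ to $w(\infty)$, we run along the path on a long annulus where $w$ is constant. This gives a map based at $y$, whose excess tends to $e(w)$ as the annulus gets longer.
\item \emph{Insertions.} If $w(\infty)=u(z_0)=y$, we put
\[
(u\,\#_\lambda\,w)(z)=\pi\bigl(u(z)+w((z-z_0)/\lambda)-y\bigr).
\]
Its excess tends to $e(u)+e(w)$ as $\lambda\to0$.
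\end{enumerate}

\subsection{Framed stable maps}\label{sub:framed}
For a class $\gamma$ and $k\geq0$, with $k\geq2$ if $\gamma=0$, put
\[
\cO^\circ_\gamma(k)=(\Mor_\gamma\times\Conf_k(\CC))/G .
\]
The action is free and proper. A point $(f,z_1,\dots,z_k)$ has an \emph{output value} $f(\infty)$ and \emph{input values} $f(z_j)$. It is the same thing as a $(k+1)$-pointed stable map with smooth domain, together with a real tangent ray at the output marking.

Let $\cO_\gamma(k)$ be the space of all $(k+1)$-pointed stable maps of genus zero and class $\gamma$, with a ray at the output marking and, at each node, a ray in the tensor product of the two tangent lines. Its points are rooted trees whose vertices are decorated by points of the spaces $\cO^\circ$, with matching values along the edges. They have no automorphisms. We have $\cO_0(k)=X\times\FM(k)$.

For the target $\PP^N$, the Kontsevich stack is smooth with normal crossing boundary~\cite{FP}, and $\cO_\gamma(k)$ is a circle bundle over its real oriented blow-up. So it is a compact real analytic manifold with corners. For the target $X$ we get a closed semianalytic subset of this manifold. It can therefore be triangulated compatibly with the stratification by trees.

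\section{A vanishing line for spaces of rational curves}\label{sec:vanish}

The result of this section says that, in low degrees, the homology of $\Mor_\gamma$ is that of its end. The idea is to resolve the end by the positions of the bubbles, and to apply a Lefschetz theorem for each finite set of positions.

\subsection{The Lefschetz estimate}
Fix a field $\Lambda$ and a class $\gamma\neq0$. Put $M=\Mor_\gamma$ and $D=\deg\gamma+n$. A point of $M$ is an $(N+1)$-tuple $f=(f_0,\dots,f_N)$ of binary forms with no common zero, up to a scalar. Let $j\colon M\to\overline M$ be the inclusion into the closure in the projective space of all such tuples. The boundary $\overline M\setminus M$ consists of the tuples in $\overline M$ that have a common zero. Put $K=Rj_*\Lambda$.

\begin{lem}\label{lem:lef}
For $p_0,\dots,p_s\in\PP^1$, let $L\subset\overline M$ be the locus where $f(p_0)=\dots=f(p_s)=0$. Then
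\[
\Ho^q(\overline M,L;K)=0\qquad\text{for }q\leq D-(s+1)(N+1).
\]
\end{lem}

\begin{proof}
Near $f$, the scheme $M$ is cut out by $h^1(f^*T_X)$ equations in a smooth scheme of dimension $h^0(f^*T_X)$ \cite[I.2.16, II.1.2]{Kol}, and $h^0-h^1=D$. Restriction to the zero set of one function lowers perverse degrees by at most one \cite[4.1.10]{BBD}. Hence $\Lambda_M\in{}^pD^{\geq D}$. Since $Rj_*$ is left $t$-exact, also $K\in{}^pD^{\geq D}$.

By Artin's theorem \cite[\S4.1]{BBD}, we have $\Ho^q_c(V,K)=0$ for $q<D$ and every affine open $V\subset\overline M$. The complement of $L$ is the union of the $r=(s+1)(N+1)$ affine open sets $\{f_b(p_a)\neq0\}$, whose intersections are affine. By Mayer--Vietoris, $\Ho^q_c(\overline M\setminus L,K)=0$ for $q\leq D-r$. This is the assertion.
\end{proof}

\subsection{Descent}
\begin{prop}\label{prop:vanish}
We have $\Ho^{\BM}_m(\Mor_\gamma,\ZZ)=0$ whenever $(m+1)(N+1)\leq\deg\gamma+n$.
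\end{prop}

\begin{proof}
These groups are finitely generated, so it suffices to prove that $\Ho^m_c(M,\Lambda)=0$ for every field $\Lambda$. This group equals $\Ho^m(\overline M,\overline M\setminus M;K)$. Put
\[
L_s=\{(f,p_0,\dots,p_s): f(p_0)=\dots=f(p_s)=0\}\subset\overline M\times(\PP^1)^{s+1}.
\]
The simplicial space $L_\bullet$ is the \v Cech nerve of the proper surjection $L_0\to\overline M\setminus M$. It maps to the \v Cech nerve of the proper surjection $\overline M\times\PP^1\to\overline M$. Proper descent \cite[\S5.3]{Del} gives a spectral sequence
\[
E_1^{s,q}=\Ho^q\bigl(\overline M\times(\PP^1)^{s+1},L_s;K\bigr)\ \Longrightarrow\ \Ho_c^{s+q}(M,\Lambda).
\]
Project to $(\PP^1)^{s+1}$. By proper base change and Lemma~\ref{lem:lef}, we get $E_1^{s,q}=0$ for $q\leq D-(s+1)(N+1)$. If $(m+1)(N+1)\leq D$, this covers every term with $s+q=m$.
\end{proof}

\section{Homological stability for pearly trees}\label{sec:pearly}

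We define $\cP$ in \S\ref{sub:def}. In \S\ref{sub:filt} we filter it so that the associated graded is a free $E_2$-algebra, and in \S\ref{sub:gens} we bound the generators. Finite generation is deduced in \S\ref{sub:fg}.

\subsection{The space of pearly trees}\label{sub:def}
\subsubsection{}
A \emph{shape} is a finite rooted tree $T$ with a root edge, in which each vertex $v$ is labelled by a class $\gamma_v$. The class is either zero or the class of a rational curve, and a vertex of class zero must have at least two children. Let $k_v$ be the number of children of $v$. By a \emph{path} we mean a Moore path $[0,\ell]\to X$ with $\ell\geq0$.

Let $Z_T$ be the space of the following data:
\begin{enumerate}[(i)]
\item a point $p_v\in\cO_{\gamma_v}(k_v)$ for each vertex $v$;
\item for each edge, a path from the corresponding input value of the parent to the output value of the child. The path on the root edge starts at $x$.
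\end{enumerate}
Let $Z_T^\circ\subset Z_T$ be the subset where each $p_v$ lies in $\cO^\circ_{\gamma_v}(k_v)$.

\begin{defn}
A \emph{pearly tree} of shape $T$ is a point of $Z_T^\circ/\Aut(T)$. Let $\cP_\beta$ be the set of pearly trees with $\sum\gamma_v=\beta$, and let $\cP_0$ be a point. Every point of $Z_T$ defines a pearly tree: expand each $p_v$ into its tree of components, and put paths of length zero on the new edges. We give $\cP_\beta$ the quotient topology from $\bigsqcup_TZ_T$.
\end{defn}

Thus a node may be smoothed when its path has length zero. There are finitely many shapes of class $\beta$. The map $Z_T\to\prod_v\cO_{\gamma_v}(k_v)$ is a fibration over a compact triangulated space, with fibre equivalent to a power of the loop space $\Omega^1X$. So $\cP_\beta$ is built by attaching the spaces $Z_T/\Aut(T)$ along cofibrations, in order of decreasing number of vertices. Trees with one vertex and a root path of length zero give a map $\Hol_\beta\to\cP_\beta$.

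\subsubsection{}
The \emph{product} $p\cdot p'$ of two pearly trees has a constant root vertex with value $x$, with $p$ and $p'$ attached at the points $\pm1$. The usual paths in $\FM(2)$ and $\FM(3)$ make it homotopy commutative and associative. Hence $\pi_0\cP$ is a commutative monoid, and it acts on $\Ho_*(\cP)$.

\begin{thm}\label{thm:fg}
There are pearly trees $y_1,\dots,y_a$, each with one vertex, such that $\Ho_i(\cP)$ is a finitely generated $\ZZ[y_1,\dots,y_a]$-module for every $i$.
\end{thm}

\subsection{A filtration}\label{sub:filt}
\subsubsection{}
The \emph{skeleton} $\Gamma$ of a shape is the labelled forest obtained by deleting the vertices of class zero and keeping the ancestor relation among the others. Its \emph{weight} is
\[
w(\Gamma)=\bigl(\#\{\text{vertices}\},\ -\#\{(v,v') : v'\text{ is a proper descendant of }v\}\bigr)\in\ZZ^2,
\]
with $\ZZ^2$ ordered lexicographically.

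For $\gamma\neq0$, call a point of $\cO_\gamma(k)$ \emph{broken} if its root component does not have class $\gamma$. Expanding an unbroken decoration, or a decoration of class zero, does not change the skeleton. Expanding a broken one increases the weight. Indeed, if it has several nonconstant components, then the number of vertices goes up. Otherwise its only nonconstant component lies above a constant root. By stability some input does not lie above that component, so a descendant is lost.

It follows that the set $F^w\subset\cP$ of trees of weight at least $w$ is closed. This filtration is finite on each $\cP_\beta$, and weights add under products.

\subsubsection{}
Let $\tau$ be a shape with no vertex of class zero, and let $\partial Z_\tau\subset Z_\tau$ be the locus where some decoration is broken. Define pointed spaces
\[
Y_\tau=(Z_\tau/\partial Z_\tau)/\Aut(\tau),\qquad Y=\bigvee_\tau Y_\tau,\qquad
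\Free(Y)=\bigvee_{s\geq0}\FM(s)_+\wedge_{\Sigma_s}Y^{\wedge s}.
\]
A point of $Y$ acts on $\Free(Y)$ by adding a labelled point to a configuration.

\begin{lem}\label{lem:gr}
There is a homotopy equivalence $\bigvee_wF^w/F^{>w}\simeq\Free(Y)$, compatible with multiplication by pearly trees with one vertex.
\end{lem}

\begin{proof}
Fix a forest $\Gamma$ with components $\tau_1,\dots,\tau_s$. Let $Z_\Gamma$ be the union of the spaces $Z_T$ over the shapes $T$ whose skeleton is identified with $\Gamma$, with the following identification. A vertex of class zero that is joined to its parent by a path of length zero may be merged into the decoration of its parent. Let $\partial Z_\Gamma$ be the locus where the decoration of some vertex of $\Gamma$ is broken.

The pearly trees with skeleton $\Gamma$ are the $\Aut(\Gamma)$-orbits in $Z_\Gamma\setminus\partial Z_\Gamma$, and $\partial Z_\Gamma$ maps to trees of greater weight. Therefore
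\[
F^w/F^{>w}=\bigvee_{w(\Gamma)=w}(Z_\Gamma/\partial Z_\Gamma)/\Aut(\Gamma).
\]

Consider a vertex of class zero in a point of $Z_\Gamma$. It is reached by a concatenation of paths, of total length $\ell$, from its nearest ancestor in $\Gamma$, or from $x$ if it has none. At time $t\in[0,1]$, move it back along this concatenation to distance $(1-t)\ell$. Do this for all vertices of class zero at once, keeping unchanged the total path that leads to each vertex of $\Gamma$.

This deformation respects the identifications, since vertices at distance zero from each other stay so. It is $\Aut(\Gamma)$-equivariant, and it preserves $\partial Z_\Gamma$ because it does not change the root component of any decoration of a vertex of $\Gamma$. At $t=1$, every vertex of class zero has been merged into a vertex of $\Gamma$ or into a constant tree at $x$. So we have a deformation retraction of $Z_\Gamma$ onto
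\[
\FM(s)\times Z_{\tau_1}\times\dots\times Z_{\tau_s}.
\]
It commutes with adding a one-vertex tree at the root. Taking the wedge over $\Gamma$ gives the lemma.
\end{proof}

\subsection{The generators}\label{sub:gens}
\begin{lem}\label{lem:Y}
Each group $\widetilde\Ho_q(Y)$ is finitely generated. The group $\widetilde\Ho_0(Y)$ has a basis $y_1,\dots,y_a$ consisting of pearly trees with one vertex.
\end{lem}

\begin{proof}
The pair $(Z_\tau,\partial Z_\tau)$ fibres over the product of the compact pairs
\[
(\cO_{\gamma_v}(k_v),\ \text{broken locus}).
\]
The fibre is a power of $\Omega^1X$. As $X$ is simply connected, the fibre is connected, its homology groups are finitely generated, and they form constant coefficient systems. The group $\Aut(\tau)$ acts freely. So each $Y_\tau$ has finitely generated homology groups, and they vanish in any range of low degrees in which those of the product of pairs vanish.

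The homology of one such pair is the Borel--Moore homology of the unbroken locus
\[
(\Mor_\gamma\times\FM_k(\CC))/G .
\]
If $k\geq2$, it is zero in all degrees, because of the factor $[0,\infty)$ in~\eqref{eq:FM}. If $k\leq1$, then in degree $q$ it is
\[
\Ho^{\BM}_{q-2k}(\Mor_\gamma/G)=\Ho^{\BM}_{q+3-2k}(\Mor_\gamma).
\]
This vanishes if $q<2k$. By Proposition~\ref{prop:vanish}, it also vanishes if $\deg\gamma\geq(q+4)(N+1)$.

Hence $\widetilde\Ho_q(Y_\tau)=0$ unless $\tau$ is a chain with at most $q/2+1$ vertices, each of degree less than $(q+4)(N+1)$. There are finitely many such chains. For $q=0$ they have one vertex.
\end{proof}

\subsection{Finite generation}\label{sub:fg}
The next lemma is a standard property of free $E_2$-algebras. It plays the role that the abelian case plays in~\cite{Ho}.

\begin{lem}\label{lem:free}
For every $i$, the $\ZZ[y_1,\dots,y_a]$-module $\widetilde\Ho_i(\Free(Y))$ is finitely generated.
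\end{lem}

\begin{proof}
By Lemma~\ref{lem:Y}, the reduced chain complex of $Y$ is homotopy equivalent to a complex $C$ of finitely generated free groups in degrees $\geq0$, in which $C_0$ has basis $y_1,\dots,y_a$. The reduced chains of $\Free(Y)$ are then equivalent to
\[
\bigoplus_sC_*(\FM(s))\otimes_{\Sigma_s}C^{\otimes s},
\]
compatibly with the operators $y_j$. Filter by the degree in $C^{\otimes s}$, and choose bases of the groups $C_q$.

In total degree $i$, the first page of the resulting spectral sequence is a finite direct sum. It is indexed by the multisets of basis elements of positive degree whose degrees add up to at most $i$. Each summand is a homology group, possibly with sign coefficients, of a union of configuration spaces of the plane. A configuration has one special point for each element of the multiset, and any numbers $n_1,\dots,n_a$ of further points of colours $y_1,\dots,y_a$.

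The polynomial ring is Noetherian, so it suffices to show that these summands are finitely generated. By the spectral sequence of a finite cover, we may order the special points and drop the signs. Forgetting the points of colour $y_j$ is then a fibration whose fibre is an unordered configuration space of a punctured plane. By the stability theorem of McDuff and Segal~\cite{McD,Seg}, multiplication by $y_j$ is an isomorphism on $\Ho_q$ once $n_j$ is large compared with $q$, whatever the other numbers are. Each individual configuration space has finitely generated homology, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fg}]
Filter $\Ho_i(\cP)$ by the images of the groups $\Ho_i(F^w)$. The associated graded module is a subquotient of
\[
\bigoplus_w \Ho_i(F^w,F^{>w})\cong\widetilde\Ho_i(\Free(Y)),
\]
by Lemma~\ref{lem:gr}. It is finitely generated by Lemma~\ref{lem:free}. Since the filtration is finite for each $\beta$, lifts of its generators generate $\Ho_i(\cP)$.
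\end{proof}

\section{From pearly trees to maps}\label{sec:real}

We now realize pearly trees by maps of small excess. To avoid obstructions, we do the gluing in $\PP^N$ and project back to $X$.

\subsection{Realization}
\begin{prop}\label{prop:real}
For every $\eps>0$ there are homomorphisms $\rho\colon\Ho_*(\cP_\beta)\to \Ho_*(\Omega^{<\eps}_\beta)$, compatible as $\eps$ varies, with the following properties.
\begin{enumerate}[(i)]
\item The composite $\Ho_*(\Hol_\beta)\to \Ho_*(\cP_\beta)\to \Ho_*(\Omega_\beta^{<\eps})$ is induced by the inclusion.
\item The monoid $\pi_0\cP$ acts on $\Ho_*(\Omega^{<\eps})$ through the loop product, and $\rho$ is equivariant.
\end{enumerate}
\end{prop}

\begin{proof}
Take a compact family of pearly trees. Reparametrize each path $c_e$ by $[0,1]$, and replace it by its piecewise geodesic interpolation at a fine set of equally spaced times. This fixes end points and constant paths. So we may assume that the paths are Lipschitz and vary continuously in the Lipschitz norm.

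\emph{Step 1: straightening.} Using the standard connection on $U(N+1)\to\PP^N$, lift $c_e$ to a path $A_e$ in $U(N+1)$ with
\[
A_e(0)=1,\qquad A_e(t)\,c_e(0)=c_e(t).
\]
If $c_e$ is constant then $A_e\equiv1$. For a vertex $v$ carrying the map $f_v$, let $B_v$ be the product of the $A_e(1)$ over the edges from the root to $v$, with the root edge on the right. The maps $B_v^{-1}f_v$ agree along every edge, so they form a framed stable map to $\PP^N$ with output value $x$. Attach it at $0$ to a parametrized sphere that is constant with value $x$.

We obtain a continuous family in the real oriented blow-up $\mathcal G$ of the space of based parametrized stable maps to $\PP^N$. As in \S\ref{sub:framed}, this is a manifold with corners. Its interior is the space of based holomorphic maps $\PP^1\to\PP^N$.

\emph{Step 2: smoothing.} Push the family a small distance $\delta$ into the interior of $\mathcal G$. We get holomorphic maps $f\colon\PP^1\to\PP^N$. Near the node of an edge $e$, the universal curve has the form $zw=t_e$, with $z$ the coordinate on the side of the parent. After the push, $t_e$ is small and nonzero.

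Let $\chi_e$ be the function on $\PP^1$ which is $0$ on the side of the parent, $1$ on the side of the child, and linear in $\log|z|$ on the annulus
\[
|t_e|^{2/3}\leq|z|\leq|t_e|^{1/3}.
\]
Different choices of local coordinates differ by bounded factors. So, using a partition of unity, we can choose $\chi_e$ continuously over the locus where the edge $e$ is present. As $\delta\to0$, the Dirichlet energy of $\chi_e$ tends to zero, and on the annulus $f$ tends uniformly to the value at the node.

\emph{Step 3: untwisting.} Put $A=\prod_eA_e(\chi_e)$, with the edges nearer the root on the right. This depends continuously on the pearly tree, because an edge can be smoothed only when $A_e\equiv1$. On the annulus of $e$, the map $Af$ is close to the path $c_e$. Elsewhere it is close to the original spheres. So its distance from $X$ tends to zero uniformly with $\delta$.

Let $r$ be the nearest point retraction onto $X$ inside $\PP^N$, and put $u=r(Af)\in\Omega_\beta$. Along $X$ the differential of $r$ is complex linear. Hence, for a constant $c$,
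\[
|\dbar u|\leq c\,\bigl(|dA|+\operatorname{dist}(Af,X)\,|df|\bigr).
\]
Here $\int|dA|^2\to0$, while $\int|df|^2$ is determined by $\beta$. So $e(u)\to0$ uniformly as $\delta\to0$.

Any two sufficiently small pushes are homotopic through small pushes. The cutoffs $\chi_e$ may be replaced, by linear interpolation, with any others of small energy that vary only where $f$ is near the value at the node. The resulting class in $\Omega^{<\eps}$ is therefore independent of the choices, and this defines $\rho$.

For (i), we have $A\equiv1$, and $f(z/\delta)$ is a small push of a based holomorphic map $f$.

For (ii), a single pearly tree has realizations of arbitrarily small excess. So the product with it preserves the condition $e<\eps$ on a compact family, and gives a well-defined operator. To realize a product of two trees, first push each factor into the interior. Then smooth the nodes of the constant root vertex with much smaller parameters, keeping the cutoffs already chosen for the factors. The result is as close as we like, in $C^0\cap W^{1,2}$, to the two realizations placed side by side.
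\end{proof}

\subsection{Bounded energy}
Let $\cK_i$ be the kernel of the map $\Ho_i(\cP)\to \Ho_i(\Omega)$ induced by $\rho$. It is a graded submodule, so by Theorem~\ref{thm:fg} it has finitely many homogeneous generators $a_1,\dots,a_r$.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Represent each $\rho(a_j)$ by a cycle in $\Omega^{<1}$. It bounds a chain in $\Omega$, and the excess is bounded on this chain. So there is $C\geq1$ such that every $\rho(a_j)$ vanishes in $\Ho_i(\Omega^{<C})$. By Proposition~\ref{prop:real}(ii), all of $\rho(\cK_i)$ vanishes there. By Proposition~\ref{prop:real}(i), a class in $\Ho_i(\Hol_\beta)$ that dies in $\Omega_\beta$ maps into $\cK_i$, and hence dies in $\Omega^{<C}_\beta$. The other inclusion of kernels is clear.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:iso}]
We use \cite[Theorem 1.3.1]{Ber}: if $X$ is rationally connected and $x$ is very general, there is a based very free sphere such that the mapping telescope of gluing it onto $\bigsqcup_\beta\Hol_\beta$ is weakly equivalent to $\Omega$, by the natural map.

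The group $\Ho_i(\Omega_0)$ is finitely generated. So $\Ho_i(\Hol_{\beta_0})\to \Ho_i(\Omega_{\beta_0})$ is surjective for some $\beta_0$. All rational curves through $x$ are free \cite[II.3.11]{Kol}, so any based sphere can be glued onto a compact family in $\Hol_{\beta_0}$. On $\Omega$ this operation is the loop product with a point, which is a homotopy equivalence. Thus surjectivity holds for all $\beta\in\beta_0+S$. Injectivity on the image is Theorem~\ref{thm:A}.

The theorem quoted also shows that $S$ generates $\Ho_2(X,\ZZ)$ as a group. If $b_2(X)=1$, it therefore contains all classes of large degree. The last assertion follows from Theorem~\ref{thm:B}, which we prove next.
\end{proof}

\section{Arbitrarily small energy}\label{sec:small}

In \S\ref{sub:graft} we show that bubbles can absorb the excess of any compact family. In \S\ref{sub:ci} we prove that $\cP_\beta$ is connected for complete intersections, and we deduce Theorem~\ref{thm:B}.

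\subsection{Absorbing the excess}\label{sub:graft}
\subsubsection{}
There is an irreducible family of very free curves whose values at $\infty$ cover $X$. This is due to Koll\'ar; see \cite[Lemma 3.1.2]{Ber}. Following \cite[\S1.5.5]{Ber}, we compose these curves with $z\mapsto z^2$. Let $\cM$ be the connected component of the space of very free maps that contains the composites.

Taking the $1$-jet at $\infty$ is a submersion $\cM\to TX$. Its image contains the zero section and is invariant under scaling, so it is surjective. Thus for each $y\in X$ and $b\in T_yX$ there is $g\in\cM$ with
\begin{equation}\label{eq:g}
g(z)=y+b/z+O(|z|^{-2})
\end{equation}
in the ambient Euclidean space. If $b$ is bounded, we can take $g$ in a fixed compact subset of $\cM$. Fix $\sigma\in\cM$ with $\sigma(\infty)=x$.

The next lemma exploits the identity $\bar z=R^2/z$ on the circle $|z|=R$.

\begin{lem}\label{lem:local}
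Let $u$ be smooth near $0$, with $u(z)=y+az+b\bar z+O(|z|^2)$. Let $g$ be as in~\eqref{eq:g}, and let $D$ be the disc $|z|\leq R$. There is a continuous family of maps $v_\lambda\colon D\to X$, for $0<\lambda\leq R^2$, which agree with $u$ on $\partial D$ and satisfy
\[
e(v_\lambda)=(1-\lambda/R^2)^2\,e(u|_D)+o(R^2)\qquad\text{as }R\to0.
\]
The error is uniform in $\lambda$ and over compact smooth families of maps $u$. For $\lambda$ small enough, $v_\lambda$ is as close as we like in $C^0\cap W^{1,2}$ to the insertion $u\,\#_\lambda\,g$, with $g$ cut off near $\infty$.
\end{lem}

\begin{proof}
Put $s=\lambda/R^2$ and $g_\lambda(z)=g(z/\lambda)$. Let $\theta$ be a cutoff function which is $0$ on $[0,1/2]$ and $1$ near $1$. Define
\[
v_\lambda=\pi(g_\lambda+h),\qquad h=u-y-sb\bar z-\theta(|z|/R)\,\bigl(g_\lambda-y-\lambda b/z\bigr).
\]
On $\partial D$ we have $\lambda b/z=sb\bar z$, so $v_\lambda=u$ there. The last term of $h$ is $O(R^2)$, with derivative $O(R)$. Hence
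\[
|h|=O(|z|),\qquad dh=a\,dz+(1-s)\,b\,d\bar z+O(R).
\]
Since $g_\lambda$ is holomorphic,
\[
|\dbar v_\lambda|=(1-s)\,|b\,d\bar z|+O\bigl(R+|g_\lambda-y|+|z|\,|dg_\lambda|\bigr).
\]
Both $|g_\lambda-y|$ and $|z|\,|dg_\lambda|$ are $O(\min(1,\lambda/|z|))$. The integral over $D$ of the square of the error is therefore
\[
O\bigl(R^4+\lambda^2\log(R/\lambda)\bigr)=o(R^2).
\]
This proves the estimate. The last assertion follows by comparing the two formulas.
\end{proof}

\begin{prop}\label{prop:graft}
Let $(u_\kappa)_{\kappa\in K}$ be a family in $\Omega$ over a finite complex $K$, and let $\eta>0$. For some $m$ there is a homotopy from $\sigma^m\cdot u$ to a family of excess less than $\eta$, during which the excess at $\kappa$ stays below $e(u_\kappa)+\eta$.
\end{prop}

\begin{proof}
Put $k=\dim K$. It is enough to reach excess at most $(1-c)\,e(u_\kappa)+\eta$, with $c>0$ depending only on $k$. We can then iterate, using smaller values of $\eta$.

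We may assume that the family is smooth and is constant outside a fixed square. Divide the square into a fine grid. In each small square choose $k+1$ disjoint discs of radius $R$, with colours $0,\dots,k$, each filling a fraction $c$ of its area. By uniform continuity of $\dbar u_\kappa$, the discs of any one colour carry excess at least $c\,e(u_\kappa)-o(1)$ as $R\to0$. There are $O(R^{-2})$ discs, and we let $m$ be their number.

\emph{Placing the bubbles.} In $\sigma^m\cdot u$, the copies of $\sigma$ are insertions at points where $u$ is constant. One at a time, shrink each copy and move its point of insertion along an arc to the centre $z_D$ of a disc $D$. Keep it attached by a neck that follows $u_\kappa$ along the arc. By \S\ref{sub:ops}, this can be done at a cost of less than $R^3$ for each disc. Call the new family $u'$. On $D$ it has the form $u_\kappa\,\#_\lambda\,w_\kappa$, where $w_\kappa$ is $\sigma$ with a neck to $u_\kappa(z_D)$.

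\emph{Emptying one disc at one parameter.} Fix $\kappa_0$ and $D$, and choose $g$ as in Lemma~\ref{lem:local} for the map $u_{\kappa_0}$ at $z_D$. The space $\cM$ is connected and $X$ is simply connected. So $w_{\kappa_0}$ can be deformed to a cut-off copy of $g$, through maps based at $u_{\kappa_0}(z_D)$ that consist of a member of $\cM$ and a neck. These maps can be chosen with excess $O(R^3)$.

Shrink $\lambda$ far enough, perform this deformation, and then let $\lambda$ grow to $R^2$ through the maps $v_\lambda$. We get a path $(v^t)_{t\in[0,1]}$ of maps on $D$ with fixed boundary values. It starts at $u'_{\kappa_0}|_D$, ends with excess $o(R^2)$, and never has excess above $e(u_{\kappa_0}|_D)+o(R^2)$. For $\kappa$ near $\kappa_0$, the path
\[
\pi(v^t+u'_\kappa-u'_{\kappa_0})
\]
has the same properties for $\kappa$, by continuity of the excess.

\emph{Patching.} Triangulate $K$ finely. The closed stars, in the second barycentric subdivision, of the barycentres of the simplices cover $K$. The stars that belong to simplices of the same dimension $j$ are disjoint. Enlarge them slightly, keeping them disjoint. If the triangulation is fine enough, paths as above exist over each enlarged star, for all discs.

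Over an enlarged star of dimension $j$, run these paths in the discs of colour $j$, with the time multiplied by a cutoff function equal to $1$ on the original star. Different colours use disjoint discs, so this defines a homotopy of the whole family. The excess never rises by more than $m\cdot o(R^2)=o(1)$. At the end, for each $\kappa$, all the discs of at least one colour have been emptied. Taking $R$ small finishes the proof.
\end{proof}

\begin{cor}\label{cor:lag}
Let $X$ be any Fano manifold. For every $i$ and $\eps>0$ there is $m$ such that $\rho(\sigma^m\cdot\cK_i)=0$ in $\Ho_i(\Omega^{<\eps})$.
\end{cor}

\begin{proof}
Represent $\rho(a_j)$ by a cycle in $\Omega^{<\eps/2}$, and choose a chain in $\Omega$ that it bounds. Apply Proposition~\ref{prop:graft} to this chain with $\eta=\eps/2$. It shows that $\sigma^m\cdot\rho(a_j)=0$ in $\Ho_i(\Omega^{<\eps})$ for large $m$. Choose one $m$ for all the generators $a_j$.
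\end{proof}

\subsection{Complete intersections}\label{sub:ci}
Let $X\subset\PP^N$ be a smooth Fano complete intersection of dimension $n\geq3$ and index $\iota$. Then $\Ho_2(X,\ZZ)=\ZZ$. We write $\cP_d$ for the trees of degree $d$ with respect to a hyperplane.

\begin{prop}\label{prop:conn}
The space $\cP_d$ is nonempty and connected for every $d\geq1$.
\end{prop}

\begin{proof}
Since $X$ is simply connected, any genus zero stable map defines an element of the monoid $\pi_0\cP$, and this element is invariant under deformation. By sliding subtrees down to the root, the class of a pearly tree is the product of the classes of its nonconstant components.

The lines on $X$ form a nonempty connected family \cite[Th\'eor\`eme 2.1]{DM}. Call their class $\ell$. We prove by induction on $d\geq2$ that every rational curve of degree $d$ has class $\ell^d$.

\emph{The case $\iota d\geq3$.} Let $Q$ be the projective variety of nonzero tuples of binary forms of degree $d$ that satisfy the equations of $X$. The number of equations is $\iota d+n$ less than the dimension of the ambient projective space. By Grothendieck's connectedness theorem \cite[Exp.~XIII, \S2]{SGA2}, $Q$ stays connected after removing a closed subset of dimension less than $\iota d+n-1$. Remove the tuples of the form $l^d\cdot y$, with $l$ a linear form and $y\in X$. They form a closed subset of dimension $n+1$, so the complement $Q'$ is connected.

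Write a point of $Q'$ as $h\cdot f$, where $h$ is the greatest common divisor of the entries and $f$ is a map to $X$. Assign to it the class $[f]\,\ell^{\deg h}$. Suppose that $h\cdot f$ specializes to $h'\cdot f'$ in $Q'$. The stable limit of $f$ then consists of $f'$ and some trees of bubbles, of total degree $\deg h'-\deg h$. Each tree has degree less than $d$, by the definition of $Q'$. By induction, $[f]=[f']\,\ell^{\deg h'-\deg h}$.

So the class we assigned is constant on $Q'$. It equals $\ell^d$ at the points where $f$ is constant, and it equals $[f]$ at the points where $h=1$.

\emph{The case $\iota=1$, $d=2$.} A double cover of a line degenerates to two lines. So it suffices to show that every connected component of the Hilbert scheme of conics on $X$ contains a singular conic.

We first check that a general $X$ of the given multidegree contains one. Its lines form a smooth projective variety of dimension $n-2$ \cite[Th\'eor\`eme 2.1]{DM}. Suppose that $X$ contains no singular conic. Then the map from the universal line to $X$ is injective, since no two lines meet. It is also an immersion, because a nonzero section of the normal bundle of a line with a zero would give a planar double line in $X$. So its image is a smooth divisor whose degree on a line is $\iota-2=-1$. This is impossible, as $X$ has Picard number one.

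Now let $B$ be the space of tuples of equations of the given multidegree. Let $I\to B$ be the variety of pairs consisting of a conic in $\PP^N$ and a tuple vanishing on it. It is a product of projective bundles over the Hilbert scheme of conics in $\PP^N$, so it is irreducible. Let $I\to B'\to B$ be the Stein factorization. The closed locus of singular conics in $I$ dominates $B$, so it surjects onto the irreducible variety $B'$. Hence it meets every connected component of every fibre of $I\to B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Proposition~\ref{prop:conn}, $\pi_0\cP$ is freely generated by $\ell$. So the $y_j$ and $\sigma$ act as powers of $\ell$, and $\cK_i$ is a finitely generated $\ZZ[\ell]$-module. Take $m$ as in Corollary~\ref{cor:lag}. Every element of $\cK_i$ of sufficiently large degree lies in $\sigma^m\cdot\cK_i$, and hence dies in $\Ho_i(\Omega^{<\eps})$. We conclude by Proposition~\ref{prop:real}(i).
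\end{proof}

\begin{rmk}
The proof uses only that $\Ho_2(X,\ZZ)=\ZZ$ and that every rational curve on $X$ has class a power of a single element $\ell\in\pi_0\cP$. Theorem~\ref{thm:B} holds for all Fano manifolds with this property. For them, Theorem~\ref{thm:fg} also gives homological stability in the usual sense: $\ell\colon\Ho_i(\cP_d)\to \Ho_i(\cP_{d+1})$ is an isomorphism for large $d$.
\end{rmk}

\end{document}
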